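\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{leetheorem}{Lee's theorem}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\id}{\mathrm{id}}
\newcommand{\area}{\mathrm{area}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Homeomorphisms under coupled flow]{Smoothing homeomorphisms between surfaces by mean curvature flow coupled with Ricci flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We show that mean curvature flow coupled with the normalized Ricci flow can be started from an arbitrary homeomorphism between closed Riemann surfaces. The initial area forms are replaced by non-atomic measures that dominate smooth area forms and correspond under the map; every homeomorphism admits such a pair. The solution is unique, consists of area-preserving diffeomorphisms at positive times, and converges exponentially to a minimal Lagrangian graph. It depends continuously on the initial map in the $C^0$ topology, uniformly up to infinite time. This extends theorems of Wang, Smoczyk, and P.-H.~Lee for smooth data. It also gives a deformation retraction of the homeomorphism group that smooths instantly and commutes with inversion and with isometries on both sides.
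\end{abstract}
\maketitle

\section{Introduction}

Let $\Sigma$ and $\tilde\Sigma$ be closed connected Riemann surfaces of the same genus. Fix $V>0$, put $\kappa=2\pi\chi(\Sigma)/V$, and choose conformal metrics $g_*$ and $\tilde g_*$ of area $V$ and Gauss curvature $\kappa$, with area forms $\omega_*$ and $\tilde\omega_*$. By a \emph{solution of the coupled flow} we mean a smooth family $(g_t,\tilde g_t,f_t)$ of the following kind. The metrics are conformal, have area $V$, and satisfy the normalized Ricci flow
\begin{equation}\label{eq:RF}
\partial_tg=(\kappa-K)g,\qquad\partial_t\tilde g=(\kappa-\tilde K)\tilde g,
\end{equation}
where $K$ and $\tilde K$ are the Gauss curvatures. The maps $f_t:\Sigma\to\tilde\Sigma$ are diffeomorphisms that preserve the area forms, $f_t^*\tilde\omega_t=\omega_t$, and their graphs $\Gamma_t$ move by mean curvature in $(M,G_t)=(\Sigma\times\tilde\Sigma,g_t\oplus\tilde g_t)$. For smooth initial data, P.-H.~Lee \cite[Theorem~1.1]{Lee26} proved the following.

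\begin{leetheorem}
Smooth metrics $g_0,\tilde g_0$ and a diffeomorphism $f_0$ with $f_0^*\tilde\omega_0=\omega_0$ are the initial values of a solution defined for all $t\ge0$. It converges smoothly and exponentially to a triple $(g_\infty,\tilde g_\infty,f_\infty)$, where the metrics have curvature $\kappa$ and $f_\infty$ is an area-preserving diffeomorphism with minimal graph. This graph is totally geodesic when $\kappa\ge0$, and $f_\infty$ is an isometry when $\kappa>0$.
\end{leetheorem}

We remove every regularity assumption on $f_0$. Call a Borel measure $\mu$ on $\Sigma$ \emph{admissible} if it has mass $V$, has no atoms, and satisfies $\mu\ge c\,\omega_*$ for some $c>0$; likewise on $\tilde\Sigma$. An \emph{initial datum} $(\mu_0,\tilde\mu_0,f_0)$ consists of two admissible measures and an orientation-preserving homeomorphism with $(f_0)_*\mu_0=\tilde\mu_0$. Area-preserving homeomorphisms between smooth metrics are examples. Moreover, \emph{every} orientation-preserving homeomorphism belongs to an initial datum, namely the one with
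\begin{equation}\label{eq:canonical}
\mu_0=\tfrac12\bigl(\omega_*+(f_0^{-1})_*\tilde\omega_*\bigr),\qquad
\tilde\mu_0=\tfrac12\bigl((f_0)_*\omega_*+\tilde\omega_*\bigr).
\end{equation}

A solution on $(0,T]$ \emph{starts from} the datum if $\omega_t\to\mu_0$ and $\tilde\omega_t\to\tilde\mu_0$ weakly and $f_t\to f_0$ uniformly as $t\to0$. A sequence of data \emph{converges} to a datum if the measures converge weakly, with a common constant $c$, and the maps converge uniformly. We prove:

\begin{theorem}\label{thm:main}
Let $(\mu_0,\tilde\mu_0,f_0)$ be an initial datum.
\begin{enumerate}[(i)]
\item Exactly one solution of the coupled flow starts from it, and this solution is defined for all $t>0$.
\item As $t\to\infty$, the solution converges smoothly and exponentially to a limit with the properties listed in Lee's theorem.
\item If data $(\mu^n_0,\tilde\mu^n_0,f^n_0)$ converge to $(\mu_0,\tilde\mu_0,f_0)$, then $f^n_t\to f_t$ uniformly on $\Sigma\times[0,\infty]$. For each $t_0>0$, the metrics and the maps converge in $C^\infty$, uniformly for $t\in[t_0,\infty]$.
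\end{enumerate}
\end{theorem}

With the choice \eqref{eq:canonical}, the flow becomes a canonical smoothing of all homeomorphisms. Let $\mathcal M\subset\mathrm{Diff}(\Sigma)$ consist of the conformal and anticonformal maps if $\kappa>0$, of the affine maps if $\kappa=0$, and of the $g_*$-area-preserving maps with minimal graph if $\kappa<0$.

\begin{corollary}\label{cor:retraction}
There is a strong deformation retraction $(R_t)_{t\in[0,\infty]}$ of $\mathrm{Homeo}(\Sigma)$ onto $\mathcal M$ with the following properties.
\begin{enumerate}[(i)]
\item The map $(f,t)\mapsto R_t(f)$ is continuous from $\mathrm{Homeo}(\Sigma)\times(0,\infty]$ to $\mathrm{Diff}(\Sigma)$ with the $C^\infty$ topology.
\item $R_t(f^{-1})=R_t(f)^{-1}$, and $R_t(\phi\circ f\circ\psi)=\phi\circ R_t(f)\circ\psi$ for all isometries $\phi,\psi$ of $g_*$.
\end{enumerate}
For the sphere, the same holds with $O(3)$ in place of $\mathcal M$.
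\end{corollary}

Lee's theorem is the closest earlier result, and we use it as an ingredient. It builds on the constant curvature case, due to Wang \cite{Wan01b,Wan08} and Smoczyk \cite{Smo02}, and on work of Han, Li, and Zhao \cite{HLZ18}; see also \cite{LW26} for recent related work. Rough initial data have been studied extensively in codimension one, for instance in \cite{EH91,Lau13}. In higher codimension there is no avoidance principle. The smoothing results \cite{Wan04,KL12,CCH12} restrict the Lipschitz constant, and the interior gradient estimate of Wan \cite{JWan24} concerns area-decreasing maps. To our knowledge, Theorem~\ref{thm:main} is new even for area-preserving homeomorphisms of a flat torus.

The homotopy type of $\mathrm{Homeo}(\Sigma)$ is classical \cite{Kne26,Ham74}. For the sphere, Dobbins \cite{Dob21} constructed a retraction onto $O(3)$ that is equivariant under $O(3)$ on the left and under the antipodal map on the right. The point of Corollary~\ref{cor:retraction} lies in properties (i) and (ii).

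\begin{remark}
Covering maps, which \cite{Lee26} also allows, reduce to homeomorphisms by lifting to a finite cover of $\tilde\Sigma$. By \eqref{eq:canonical}, the lower bound $\mu\ge c\,\omega_*$ places no restriction on the map. We have not determined whether it can be weakened to the requirement that $\mu$ have full support.
\end{remark}

Here is the plan of the paper. Section~\ref{sec:prelim} contains estimates for the Ricci flow and for the heat equation on $\Gamma_t$. Section~\ref{sec:disc} shows that this heat equation cannot concentrate in a disc of small area. Section~\ref{sec:bounds} bounds the derivatives of $f_t$ and constructs the solution. Section~\ref{sec:unique} establishes uniqueness, and Section~\ref{sec:continuity} treats continuous dependence and completes the proofs.

There are two main new arguments. The first bounds $|df_t|$ in terms of $C^0$ data. It compares two solutions of the linear heat equation on $\Gamma_t$, one with controlled energy on $\Sigma$ and the other with controlled energy on $\tilde\Sigma$. The second shows that the Floer-theoretic spectral distance between two solutions grows at most like $e^{\kappa t}$, which substitutes for the avoidance principle. The idea that the Floer degree of an intersection point controls the difference of Lagrangian angles comes from the uniqueness theorem of Thomas and Yau \cite{TY02}. For the behavior of Floer cohomology under coupled flows, see \cite{PW18}.

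{\it Conventions}. Balls $B_r$ and $C^k$ norms refer to $g_*$ and $\tilde g_*$. Statements about $\Sigma$ apply equally to $\tilde\Sigma$. The letter $C$ denotes constants that may change from line to line; along a sequence of solutions they are independent of the index.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and evolution equations}

We write $D$, $\nabla$, and $\overline\nabla$ for covariant derivatives on the factors, on $\Gamma_t$, and on $M$. Let $L=\partial_t-\Delta_{\Gamma_t}$, with the time derivative taken along the normal motion. Let $P_{s,t}\phi$ be the value at time $t$ of the solution of $Lv=0$ that equals $\phi$ on $\Gamma_s$. Using the two projections, we regard a function on $\Gamma_t$ also as a function on $\Sigma$ or on $\tilde\Sigma$.

At a given point, choose oriented orthonormal bases with $df(E_1)=\lambda\tilde E_1$ and $df(E_2)=\lambda^{-1}\tilde E_2$, where $\lambda\ge1$. Then
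\[
e_1=\frac{(E_1,\lambda\tilde E_1)}{\sqrt{1+\lambda^2}},\qquad e_2=\frac{(\lambda E_2,\tilde E_2)}{\sqrt{1+\lambda^2}}
\]
form an orthonormal basis of $T\Gamma_t$. Wang's quantity $\eta=2\lambda/(1+\lambda^2)\in(0,1]$ satisfies $\eta\,d\area=2\omega_t=2\tilde\omega_t$ on $\Gamma_t$. Since $\eta^2\ge2/(1+\lambda^2)$, every function $v$ on $\Gamma_t$ obeys
\begin{equation}\label{eq:directional}
|e_1v|^2\le\tfrac12\eta^2|dv|_{g_t}^2,\qquad|e_2v|^2\le\tfrac12\eta^2|dv|_{\tilde g_t}^2.
\end{equation}
Let $a=(g_t+f_t^*\tilde g_t)^{-1}$. With time derivatives taken at a fixed point of $\Sigma$,
\begin{equation}\label{eq:nonparametric}
\partial_tf=a^{ij}D_iD_jf,\qquad Lv=\partial_tv-a^{ij}D_iD_jv.
\end{equation}
The eigenvalues of $a$ are $1/(1+\lambda^2)$ and $\lambda^2/(1+\lambda^2)$. Thus $a>0$ and $\tr_{g_t}a=1$, however large $df$ may be.

From \cite{HLZ18} and \cite[Section~2]{Lee26} we take the inequalities
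\begin{equation}\label{eq:evolution}
\partial_t\,d\area\le(C-|H|^2)\,d\area,\qquad L\eta\ge\tfrac23|A|^2\eta-C\eta.
\end{equation}
Here $A$ and $H$ are the second fundamental form and the mean curvature of $\Gamma_t$, and $C$ is a universal multiple of $|\kappa|+\sup|K|+\sup|\tilde K|$.

\subsection{Ricci flow from an admissible measure}

A non-atomic measure $\mu$ of mass $V$ is the weak initial value of a unique smooth conformal solution $g_t=e^\ell g_*$, $t>0$, of \eqref{eq:RF}. This is due to Guedj--Zeriahi \cite{GZ17} and Di Nezza--Lu \cite{DL17}; up to the usual rescaling, it is the closed case of \cite[Theorem~1.1]{ToY23}. We need the following estimates near $t=0$.

\begin{lemma}\label{lem:RF}
Suppose that $\mu\ge c\,\omega_*$. There are $T_0,C>0$, depending only on $c$ and $g_*$, such that for $0<t\le T_0$ and $\phi\in C^2(\Sigma)$,
\begin{enumerate}[(i)]
\item $\ell\ge-C$ and $K\ge-C/t$;
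\item $|D^2\phi|_{g_t}\le C\|\phi\|_{C^2}\,t^{-1/2}$;
\item $\bigl|\int\phi\,\omega_t-\int\phi\,d\mu\bigr|\le C\|\phi\|_{C^2}\,t$.
\end{enumerate}
If admissible measures $\mu^n\ge c\,\omega_*$ converge weakly to $\mu$, then $g_t^n\to g_t$ smoothly on compact subsets of $\Sigma\times(0,\infty)$.
\end{lemma}

\begin{proof}
Assume first that $\mu$ is smooth. Put $u=e^\ell$ and $\square=\partial_t-\frac12\Delta_{g_t}$. Then
\begin{equation}\label{eq:u}
\partial_tu=\tfrac12\Delta_{g_*}\ell+\kappa(u-1),\qquad\square\ell=\kappa(1-e^{-\ell}),\qquad\square K=K(K-\kappa).
\end{equation}
The maximum principle gives $u\ge1-(1-c)e^{\kappa t}$ and $K\ge-1/t-|\kappa|$, whence (i). Since $\int u\,\omega_*=V$, we get $\int|\ell|\,\omega_*\le C$, and the first equation in \eqref{eq:u} yields (iii).

For (ii) we prove a gradient estimate of Li--Yau type. Choose a constant so that $\hat\ell=\ell+C\ge1$, and let $w=|d\ell|_{g_t}^2$. By Bochner's formula,
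\[
\square w=-|D^2\ell|^2+\kappa(2e^{-\ell}-1)w\le-|D^2\ell|^2+Cw.
\]
Consider a positive maximum of $tw/\hat\ell^2$ on $\Sigma\times[0,T_0]$, and take a $g_t$-orthonormal basis whose first vector is parallel to $D\ell$. At this point $dw/w=2\,d\ell/\hat\ell$, so $\ell_{11}=w/\hat\ell$, and
\[
0\le\square\log\frac{tw}{\hat\ell^2}\le\frac Ct-\frac{\ell_{11}^2+\ell_{22}^2}w+\frac w{\hat\ell^2}=\frac Ct-\frac{\ell_{22}^2}w.
\]
Also $\ell_{11}+\ell_{22}=2\kappa e^{-\ell}-2K\le C/t$. Hence $w/\hat\ell\le C/t+C\sqrt{w/t}$ at the maximum, and so $tw\le C\hat\ell^2$ everywhere. The formula for the conformal change of the Hessian now gives
\[
|D^2\phi|_{g_t}\le C\|\phi\|_{C^2}\bigl(e^{-\ell}+e^{-\ell/2}\sqrt w\bigr).
\]
Since $e^{-\ell/2}\hat\ell$ is bounded, this proves (ii).

Next we bound $\ell$ from above, by a potential argument in the spirit of \cite{GZ17,ToY23}. The function $\psi=\int_0^te^{-\kappa s}\ell_s\,ds$ has bounded mean and satisfies $\frac12\Delta_{g_*}\psi=e^{-\kappa t}(u_t-1)-(u_0-1)$. If $\mathcal G$ is a Green operator of $-\Delta_{g_*}$ with non-negative kernel, it follows that $\psi\le2\mathcal G\mu+C$. By (i), $\ell_s\ge\ell_t-C\log(t/s)$ for $s<t$. Therefore
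\begin{equation}\label{eq:potential}
\ell_t\le Ct^{-1}(\mathcal G\mu+1).
\end{equation}
Choose $r$ so that every ball of radius $r$ has $\mu$-mass at most a small fixed multiple of $t$. The kernel of $\mathcal G$ has a logarithmic singularity, so \eqref{eq:potential} and Jensen's inequality bound $\|u_t\|_{L^2}$ in terms of $r$ and $t$, as in \cite{BM91}. This bounds $\mathcal G\omega_t$, and \eqref{eq:potential} restarted at time $t$ then bounds $\ell_{2t}$. Thus the equation for $u$ is uniformly parabolic on compact subintervals of $(0,T_0]$, and all derivatives of $u$ are bounded there.

Along a weakly convergent sequence with non-atomic limit, the radius $r$ can be chosen uniformly. Approximate a general $\mu$ by smooth measures $\mu^n\ge c\,\omega_*$. The flows subconverge smoothly for $t>0$. Every limit attains $\mu$ by (iii), and so equals $g_t$ by uniqueness. All the bounds therefore hold for $g_t$, and the same compactness argument then proves the last assertion.
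\end{proof}

We decrease $T_0$ so that $|\kappa|T_0\le\frac12$ and $2\pi T_0\le V$.

\subsection{A $C^0$ estimate}

By \eqref{eq:nonparametric} and Lemma~\ref{lem:RF}(ii), a time-independent function $\phi$ on either factor satisfies $|L\phi|\le C\|\phi\|_{C^2}t^{-1/2}$. This bound is integrable at $t=0$, so the maximum principle gives:

\begin{lemma}\label{lem:C0}
Consider a solution starting from an initial datum, and smooth maps $\phi:\Sigma\to\R^N$ and $\tilde\phi:\tilde\Sigma\to\R^N$. For $0<s<t\le T_0$,
\begin{align}
\label{eq:displacement}|P_{s,t}\phi-\phi|&\le C\|\phi\|_{C^2}\sqrt t,\\
\label{eq:C0}\max_{\Gamma_t}|\phi-\tilde\phi|&\le\max_{\Gamma_0}|\phi-\tilde\phi|+C\bigl(\|\phi\|_{C^2}+\|\tilde\phi\|_{C^2}\bigr)\sqrt t,
\end{align}
where $C$ depends only on $c$, $g_*$, and $\tilde g_*$.
\end{lemma}

\subsection{The heat equation on the graph}

The next two estimates involve the metrics but not the map. The first rests on a classical identity for non-divergence equations in two variables; compare \cite{Tal65}.

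\begin{lemma}\label{lem:energy}
If $Lv=0$, then $\mathcal E(v)=\int_\Sigma|dv|^2_{g_t}\omega_t$ satisfies
\[
\frac d{dt}\mathcal E(v)\le-\int_\Sigma K|dv|_{g_t}^2\omega_t.
\]
The corresponding inequality holds for $\tilde{\mathcal E}(v)=\int_{\tilde\Sigma}|dv|^2_{\tilde g_t}\tilde\omega_t$.
\end{lemma}

\begin{proof}
In an eigenbasis of $a$, the relation $a_1+a_2=1$ gives
\[
(a^{ij}v_{ij})\Delta_{g_t}v=a_1v_{11}^2+a_2v_{22}^2+v_{11}v_{22}\ge\det D^2v.
\]
The energy is conformally invariant, so $\frac d{dt}\mathcal E=-2\int(\partial_tv)\Delta_{g_t}v\,\omega_t\le-2\int\det D^2v\,\omega_t$. By Bochner's formula, the last expression equals $-\int K|dv|^2\omega_t$.
\end{proof}

The second is a form of Huisken's monotonicity formula \cite{Hui90}.

\begin{lemma}\label{lem:mean}
If $LW\le0$ on $[t,t']$, then $\max_{\Gamma_{t'}}W\le C\int_{\Gamma_t}W_+$, where $C$ depends only on $t'-t$ and on smooth bounds for $\ell$ and $\tilde\ell$ on $[t,t']$.
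\end{lemma}

\begin{proof}
Fix $p\in\Gamma_{t'}$. Let $\Phi=\psi(\dist_{G}(\cdot,p))^2$, where $\psi(r)=r$ near $0$, $0\le\psi'\le1$, and $\psi$ is constant beyond a radius smaller than the injectivity radius. Then
\[
|\overline\nabla\Phi|^2\le4\Phi,\qquad\partial_t\Phi+\tr_\Pi\overline\nabla^2\Phi\ge4-C_0\Phi
\]
for every $2$-plane $\Pi$. Solve $\sigma'=-1-C_0\sigma$ with $\sigma(t')=0$, and put $\rho=(4\pi\sigma)^{-1}e^{-\Phi/4\sigma}$. We compute
\[
\partial_t\rho+\tr_\Pi\overline\nabla^2\rho+\frac{|\overline\nabla^\perp\rho|^2}\rho
\le\Bigl(\frac{\Phi}{4\sigma^2}(\sigma'+1+C_0\sigma)-\frac{\sigma'+1}\sigma\Bigr)\rho=C_0\rho.
\]
Since $LW_+\le0$ weakly and $2H\cdot\overline\nabla\rho-|H|^2\rho\le|\overline\nabla^\perp\rho|^2/\rho$, inequality \eqref{eq:evolution} gives $\frac d{dt}\int W_+\rho\le C\int W_+\rho$. The integral tends to $W_+(p)$ at time $t'$, and $\rho\le C$ at time $t$.
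\end{proof}

\section{Non-concentration in small discs}\label{sec:disc}

\begin{proposition}\label{prop:disc}
Let $0<t_1<t_2\le T_0$. Let $B_r\subset B_{2r}\subset\Sigma$ be concentric balls, with $2r$ below the injectivity radius of $g_*$, such that
\[
\area_{g_{t_1}}(B_{2r})\le\pi(t_2-t_1).
\]
Suppose that $v\ge0$ solves $Lv=0$ on $[t_1,t_2]$, and that $v\ge1$ on $\Sigma\setminus B_r$ at time $t_1$. Then $v\ge c_1>0$ everywhere at time $t_2$. The constant $c_1$ depends only on $g_*$, $r$, $t_2-t_1$, and $\|\ell\|_{C^3(\Sigma\times[t_1,t_2])}$.
\end{proposition}

Constants in this section have the dependence just stated. In particular, they do not depend on the ellipticity of $a$. In the worst case, $L$ diffuses only along the level curves of $v$, which then move by curve shortening. Along the Ricci flow, such a curve loses enclosed area at the rate $2\pi$, up to normalization, whatever the curvature of the metric. The disc therefore disappears before time $t_2$, and we use it as a barrier.

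\subsection{Shrinking discs}

We use Grayson's theorem \cite{Gra89}: on a closed surface with a fixed metric, an embedded closed curve moving by curve shortening stays smooth and embedded, either forever or until it shrinks to a point.

\begin{lemma}\label{lem:discs}
For every small $\epsilon>0$, there are $t_e\le t_2$ and smoothly bounded open discs $\Omega_t$, $t\in[t_1,t_e)$, continuous and piecewise smooth in $t$, with the following properties. We have $\Omega_{t_1}=B_{2r}$, the discs shrink to a point as $t\to t_e$, and the inward speed of $\partial\Omega_t$ is at most $k+C_1\epsilon(1+|k|)$. Here the speed and the geodesic curvature $k$ refer to $g_t$.
\end{lemma}

\begin{proof}
Divide $[t_1,t_2]$ into intervals of length at most $\epsilon$. On each interval, move the curve by curve shortening for the metric frozen at the left endpoint. The frozen metric is $C\epsilon$-close to $g_t$ in $C^1$, so the speed differs from $k$ by at most $C_1\epsilon(1+|k|)$.

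The frozen length decreases at the rate given by the integral of the squared frozen curvature, and it jumps by a factor at most $1+C\epsilon$ at each of the $O(1/\epsilon)$ switches. Hence the length and $\int\!\int k^2\,ds\,dt$ are bounded independently of $\epsilon$, and so is $\int\!\int(1+|k|)\,ds\,dt$. By the Gauss--Bonnet theorem, $m(t)=\area_{g_t}(\Omega_t)$ satisfies
\begin{align*}
m'&\le\int_{\Omega_t}(\kappa-K)\omega_t-\int_{\partial\Omega_t}k+C\epsilon\int_{\partial\Omega_t}(1+|k|)\\
&=\kappa m-2\pi+C\epsilon\int_{\partial\Omega_t}(1+|k|).
\end{align*}
Consequently,
\[
e^{-\kappa(t-t_1)}m(t)\le\pi(t_2-t_1)-2\pi e^{-1/2}(t-t_1)+C\epsilon.
\]
For small $\epsilon$, the right-hand side is negative at $t=t_2$, so the curve shrinks to a point by that time. The same inequality keeps $m(t)$ bounded away from $V$. Thus it is $\Omega_t$, and not its complement, that disappears.
\end{proof}

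\subsection{Proof of Proposition~\ref{prop:disc}}

Let $d=\dist_{g_t}(\cdot,\Sigma\setminus\Omega_t)$. Fix $\rho_0>0$ small compared with the curvature scale and the injectivity radii of the metrics $g_t$, and smaller than $\dist_{g_{t_1}}(B_r,\partial B_{2r})$. We first show that
\begin{equation}\label{eq:distance}
L(d^2)\ge-10b-C(d^2+\epsilon^2)\quad\text{where }0<d<\rho_0,\qquad b=a(Dd,Dd).
\end{equation}
This is meant in the barrier sense: it holds at the given point $(x,t)$ for a smooth function that equals $d$ there and lies above $d$ at nearby points and earlier times.

Let $z\in\partial\Omega_t$ be nearest to $x$. Let $y$ be the normal coordinate at $x$ in the direction perpendicular to the geodesic from $z$ to $x$. Parametrize the moving boundary by $z(s,t')$, where $s$ is arclength at time $t$, oriented like $y$, and $z(0,t)=z$. Our barrier is
\[
\bar d(x',t')=\dist_{g_{t'}}\bigl(x',z(\beta y(x'),t')\bigr),\qquad\beta=\sqrt{1+C_1\epsilon\operatorname{sgn}k},
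\]
with $k$ evaluated at $(z,t)$. At $(x,t)$, only the $yy$ component of $D^2\bar d$ can be nonzero, and $a^{yy}=1-b$. The variation formulas for length give
\[
\bar d_{yy}\le\frac{(1-\beta)^2}d-\beta^2k+Cd,\qquad\partial_t\bar d\ge-k-C_1\epsilon(1+|k|)-Cd.
\]
Since $\beta^2k=k+C_1\epsilon|k|$, it follows that
\[
L\bar d\ge-b\beta^2k-C(d+\epsilon+\epsilon^2/d).
\]
We have $\beta^2\le2$, and $k\le2/d$ because $z$ is a nearest point. Now \eqref{eq:distance} follows from $L(\bar d^2)=2dL\bar d-2b$. Where $d=0$, we use instead the squared distance to a smooth path through $(x,t)$ that stays outside the discs. This gives $L(d^2)\ge-2$.

Set $\rho(t)=\rho_0e^{-N(t-t_1)}$ and $q=\rho^2-d^2$. Choose $N$ larger than the constant in \eqref{eq:distance}, and then choose $\epsilon\le\rho(t_2)$. Where $0<d<\rho$, we obtain $Lq\le10b$ and
\[
L(q^2)\le b(20q-8d^2).
\]
The right-hand side is positive only if $\rho^2=q+d^2\le\frac72q$. Hence $L(q^2)\le70q^2/\rho^2$, and this also holds where $d=0$. For $N'=71/\rho(t_2)^2$, the function
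\[
\zeta=\rho_0^{-4}e^{-N'(t-t_1)}q_+^2
\]
therefore satisfies $L\zeta<0$ in the barrier sense wherever it is positive. At time $t_1$ it vanishes on $B_r$ and is at most $1$, so $\zeta\le v$. The maximum principle preserves this inequality up to time $t_e$.

Shortly before $t_e$ we have $d\le\rho/2$ on all of $\Sigma$, and hence
\[
v\ge\tfrac9{16}e^{-(N'+4N)(t_2-t_1)}.
\]
This lower bound persists until $t_2$, which proves Proposition~\ref{prop:disc}. \qed

\section{Uniform bounds at positive times}\label{sec:bounds}

\begin{proposition}\label{prop:bounds}
Suppose that data $(\mu_0^n,\tilde\mu_0^n,f_0^n)$ converge to a datum $(\mu_0,\tilde\mu_0,f_0)$, and that solutions $(g_t^n,\tilde g_t^n,f_t^n)$ on $(0,T_0]$ start from them. Then all derivatives of $f^n_t$ are bounded on $\Sigma\times[t_0,T_0]$, independently of $n$, for each $t_0>0$.
\end{proposition}

The main step is a lower bound for $\eta$. Since $f_0$ is a homeomorphism, the coordinate functions of $\Sigma$ are uniformly close, on the graph, to smooth functions on $\tilde\Sigma$. We evolve both sets of functions by the heat equation. Where $\eta$ is small, \eqref{eq:directional} makes the first solution nearly constant along $e_1$ and the second nearly constant along $e_2$. The two stay close, so almost no variance is produced there. Proposition~\ref{prop:disc}, however, forces a definite amount of variance.

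We omit the index $n$, and we may discard finitely many terms of the sequence. By Lemma~\ref{lem:RF}, the metrics satisfy uniform smooth bounds away from $t=0$. Fix $t_2\in(0,T_0/2]$ and a smooth embedding $\iota:\Sigma\to\R^N$ with $|\iota|\le1$.

\subsection{A lower bound for the variance}

\begin{lemma}\label{lem:variance}
There are $t_1\in(0,t_2)$ and $c_2>0$ such that, for every $s\in(0,t_1)$,
\[
P_{s,t_2}(|\iota|^2)-|P_{s,t_2}\iota|^2\ge2c_2\quad\text{on }\Gamma_{t_2}.
\]
\end{lemma}

\begin{proof}
Since $\mu_0$ has no atoms, there is a small $r$ such that every ball of radius $3r$ has $\mu_0^n$-mass at most $\pi t_2/4$. Choose $\delta>0$ so that, for each $z\in\R^N$, the set $\{|\iota-z|^2<2\delta\}$ lies in some ball $B_r$. By Lemma~\ref{lem:RF}(iii) and \eqref{eq:displacement}, we can choose $t_1\le t_2/2$ so small that every ball of radius $2r$ has $g_{t_1}$-area at most $\pi t_2/2$, and
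\[
P_{s,t_1}(|\iota-z|^2)\ge|\iota-z|^2-\delta\qquad\text{for }0<s<t_1\text{ and }|z|\le1.
\]
The left-hand side is non-negative, and it is at least $\delta$ outside $B_r$. Proposition~\ref{prop:disc} gives $P_{s,t_2}(|\iota-z|^2)\ge c_1\delta$. At a point $p\in\Gamma_{t_2}$, take $z=(P_{s,t_2}\iota)(p)$.
\end{proof}

The constant $c_2$ does not depend on $s$. All later constants are allowed to.

\subsection{A lower bound for $\eta$}

Put $\epsilon=\sqrt{c_2/2}$, and choose a smooth map $\tilde\iota:\tilde\Sigma\to\R^N$ with $|\iota-\tilde\iota\circ f_0|\le\epsilon/3$. By \eqref{eq:C0}, there is $s\in(0,t_1)$ such that $|\iota-\tilde\iota|\le\epsilon$ on $\Gamma_s$ for all large $n$. Fix this $s$. For $t\ge s$, define $v=P_{s,t}\iota$, $\tilde v=P_{s,t}\tilde\iota$, and
\[
w=P_{s,t}(|\iota|^2)-|v|^2+2|v-\tilde v|^2-2\epsilon^2.
\]
The maximum principle gives $|v-\tilde v|\le\epsilon$. Together with Lemma~\ref{lem:variance}, this shows that
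\[
w\le1,\qquad w\le0\text{ at time }s,\qquad w\ge c_2\text{ at time }t_2.
\]
Since $|\nabla v|^2\le|e_1v|^2+2|e_2\tilde v|^2+2|\nabla(v-\tilde v)|^2$, we obtain from \eqref{eq:directional} that
\begin{equation}\label{eq:key}
Lw=2|\nabla v|^2-4|\nabla(v-\tilde v)|^2\le\eta^2\bigl(|dv|_{g_t}^2+2|d\tilde v|_{\tilde g_t}^2\bigr).
\end{equation}

By \eqref{eq:evolution}, the function $\hat\eta=e^{C(t-s)}\eta\ge\eta$ satisfies $L\hat\eta\ge0$ on $[s,T_0]$ for a suitable $C$. For $\Lambda>0$, let $U=(w-\Lambda\hat\eta)_+$. Then $\eta<1/\Lambda$ wherever $U>0$. Using \eqref{eq:key}, \eqref{eq:evolution}, and $\eta\,d\area=2\omega_t=2\tilde\omega_t$, we find
\[
\frac d{dt}\int_{\Gamma_t}U\le C\int_{\Gamma_t}U+\frac2\Lambda\bigl(\mathcal E(v)+2\tilde{\mathcal E}(\tilde v)\bigr).
\]
At time $s$, the two energies are those of the fixed maps $\iota$ and $\tilde\iota$. They stay bounded by Lemma~\ref{lem:energy}. Since $U=0$ at time $s$, we conclude that
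\[
\int_{\Gamma_{t_2}}(c_2-\Lambda\hat\eta)_+\le\int_{\Gamma_{t_2}}U\le\frac C\Lambda,
\]
with $C$ independent of $\Lambda$. Lemma~\ref{lem:mean}, applied to $W=c_2-\Lambda\hat\eta$, yields $c_2-\Lambda\hat\eta\le C/\Lambda$ on $\Gamma_{2t_2}$. Taking $\Lambda=2C/c_2$, we get $\hat\eta\ge c_2/(2\Lambda)$ at time $2t_2$, and hence at all later times up to $T_0$. As $t_2$ was arbitrary,
\begin{equation}\label{eq:eta}
\eta\ge C_{t_0}^{-1}\quad\text{and}\quad|df_t|\le C_{t_0}\qquad\text{on }[t_0,T_0],\text{ for every }t_0>0.
\end{equation}

\subsection{The second fundamental form}

We claim that $(t-t_0)|A|^2\le C_{t_0}$ on $[t_0,T_0]$. The argument is a variant of Wang's blow-up analysis \cite{Wan01a}. If the claim fails along a subsequence, rescale by $|A|$ at points where this quantity is maximal. By \eqref{eq:eta}, a limit is a mean curvature flow $(S_t)_{t\le0}$ in $\R^4$ of entire graphs with uniformly bounded gradient. It satisfies $|A|\le1$, $|A|(0,0)=1$, $\eta\ge C^{-1}$, and $L\eta\ge\frac23|A|^2\eta$.

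Let $\rho$ be the backward heat kernel centered at $(0,0)$. By Huisken's formula, $\int_{S_t}\rho$ is non-increasing with limit $1$ as $t\to0$, and
\[
\frac d{dt}\int_{S_t}(2-\eta)\rho\le-C^{-1}\int_{S_t}|A|^2\rho.
\]
The gradient bound makes $\int_{S_t}\rho$ bounded. Hence $|t_j|\int_{S_{t_j}}|A|^2\rho\to0$ for some sequence $t_j\to-\infty$.

The surfaces $|t_j|^{-1/2}S_{t_j}$ are graphs of uniformly Lipschitz maps whose Hessians tend to zero in $L^2_{\rm loc}$. They stay at bounded distance from the origin, because their Gaussian areas are at least $1$. By Poincar\'e's inequality, a subsequence of these maps converges to an affine map, locally uniformly and in $W^{1,2}_{\rm loc}$. It follows that $\lim_j\int_{S_{t_j}}\rho\le1$.

Thus $\int_{S_t}\rho\equiv1$, and $S_t=\sqrt{-t}\,S_{-1}$. Since $|A|\le1$ up to time $0$, the flow is flat, contradicting $|A|(0,0)=1$. This proves the claim.

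Now $df$ and $D^2f$ are bounded at positive times, and Schauder estimates for \eqref{eq:nonparametric} finish the proof of Proposition~\ref{prop:bounds}. \qed

\subsection{Compactness and existence}

\begin{corollary}\label{cor:compact}
In the setting of Proposition~\ref{prop:bounds}, a subsequence converges smoothly on compact subintervals of $(0,T_0]$ to a solution starting from $(\mu_0,\tilde\mu_0,f_0)$. The maps converge uniformly on $\Sigma\times[0,T_0]$.
\end{corollary}

\begin{proof}
Lemma~\ref{lem:RF} and Proposition~\ref{prop:bounds} give a smooth limit for $t>0$. The limit maps preserve area and have degree one, so they are diffeomorphisms. Apply \eqref{eq:C0} with $\tilde\phi$ an embedding of $\tilde\Sigma$ and $\phi$ an arbitrarily close smooth approximation of $\tilde\phi\circ f_0$. This shows that
\[
\lim_{\delta\to0}\ \limsup_{n\to\infty}\ \sup_{\Sigma\times[0,\delta]}\dist_{\tilde g_*}(f_t^n,f_0)=0,
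\]
which gives the remaining assertions.
\end{proof}

\begin{corollary}\label{cor:existence}
From every initial datum there starts a solution that is defined for all $t>0$ and satisfies Theorem~\ref{thm:main}(ii).
\end{corollary}

\begin{proof}
The measure $\mu_0$ dominates both $c\,\omega_*$ and $c\,(f_0^{-1})_*\tilde\omega_*$. Hence
\[
\mu_0=\tfrac c2\bigl(\omega_*+(f_0^{-1})_*\tilde\omega_*\bigr)+\nu,\qquad\nu\ge0.
\]
Every homeomorphism of closed surfaces is a uniform limit of diffeomorphisms \cite{Mun60}. Choose diffeomorphisms $f_0^n\to f_0$, and smooth measures $\nu^n\ge0$ of the same mass as $\nu$ that converge weakly to $\nu$. Put
\[
\mu_0^n=\tfrac c2\bigl(\omega_*+(f_0^n)^*\tilde\omega_*\bigr)+\nu^n,\qquad\tilde\mu_0^n=(f_0^n)_*\mu_0^n.
\]
These are smooth data with constant $c/2$. They converge to the given datum, because $(f_0^n)^{-1}\to f_0^{-1}$ uniformly. Lee's theorem provides solutions starting from them, and Corollary~\ref{cor:compact} provides a limit on $(0,T_0]$. We continue it from time $T_0$ by Lee's theorem.
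\end{proof}

\section{Uniqueness}\label{sec:unique}

\begin{proposition}\label{prop:unique}
Two solutions on $(0,T]$ that start from the same datum coincide.
\end{proposition}

The two pairs of metrics agree, by uniqueness for the Ricci flow. Call the two families of maps $f_t$ and $f_t'$. We first pass to a fixed symplectic form. By the Oxtoby--Ulam theorem \cite{OU41,Fat80}, two non-atomic measures of full support and equal mass on $\Sigma$ are related by an orientation-preserving homeomorphism. Choose such a map $\psi_0$ with $(\psi_0)_*\mu_0=\omega_*$. Corollary~\ref{cor:existence} gives a smooth family of area-preserving diffeomorphisms $\psi_t:(\Sigma,\omega_t)\to(\Sigma,\omega_*)$ that tends uniformly to $\psi_0$. Set
\[
F_t=f_t\circ\psi_t^{-1},\qquad F_t'=f_t'\circ\psi_t^{-1},\qquad h_t=(F_t')^{-1}\circ F_t.
\]
Then $h_t$ preserves $\omega_*$, and $h_t\to\id$ uniformly as $t\to0$. Its velocity is described by the closed $1$-form $\sigma_t=\omega_*(\partial_th_t,dh_t\,\cdot\,)$.

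We will show that $h_t$ is Hamiltonian and that its spectral norm grows at most like $e^{\kappa t}$. That norm is a difference of actions at two fixed points. These play the role of the maximum and the minimum in the usual maximum principle.

\subsection{The Lagrangian angle}

An element $B$ of the universal cover $\widetilde{SL}(2,\R)$ acts by an increasing diffeomorphism on $\R$, viewed as the universal cover of the circle of directions. Write $B\ge\id$ if $B(\vartheta)\ge\vartheta$ for all $\vartheta$, and similarly $B\le\id$. These conditions are invariant under conjugation. Put
\[
\Theta(B)=\frac1{2\pi}\int_0^{2\pi}(B(\vartheta)-\vartheta)\,d\vartheta.
\]
A positive symmetric matrix has mean rotation zero, by reflection in an eigendirection. Hence $\Theta(B)$ is the lifted rotation angle in the polar decomposition of $B$. Since every $B'$ acts by an increasing map,
\begin{equation}\label{eq:monotone}
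B\ge\id\implies\Theta(B'B)\ge\Theta(B'),\qquad B\le\id\implies\Theta(B'B)\le\Theta(B').
\end{equation}

Take oriented orthonormal frames $(E_i)$ of $T\Sigma$ and $(\tilde E_i)$ of $f^*T\tilde\Sigma$. Their connection forms $\tau=g(DE_1,E_2)$ and $\tilde\tau=\tilde g(D\tilde E_1,\tilde E_2)$ satisfy $d\tau=-K\omega$ and $d\tilde\tau=-f^*(\tilde K\tilde\omega)$. Let $\theta$ be the polar angle of the matrix of $df$. The standard formula for the mean curvature form reads
\begin{equation}\label{eq:angle}
\tilde\omega_t(\partial_tf,df\,\cdot\,)=-(d\theta+\tilde\tau-\tau).
\end{equation}

Since the sign matters, we verify it. The right-hand side is independent of the frames, so we may take them parallel at a given point, with $df=\operatorname{diag}(\lambda,\lambda^{-1})$ there. Then $\theta_j=(f^2_{1j}-f^1_{2j})/(\lambda+\lambda^{-1})$, and differentiating $\det df=1$ gives $f^1_{1j}=-\lambda^2f^2_{2j}$. By \eqref{eq:nonparametric}, the values of the left-hand side on $E_1$ and $E_2$ are
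\[
-\lambda\,\frac{f^2_{11}+\lambda^2f^2_{22}}{1+\lambda^2}=-\theta_1,\qquad\lambda^{-1}\,\frac{f^1_{11}+\lambda^2f^1_{22}}{1+\lambda^2}=-\theta_2.
\]

\subsection{Integrating the velocity along a path}

Fix $t$, an area-preserving isotopy $(h^\xi)_{\xi\in[0,1]}$ from $\id$ to $h_t$, and a path $\beta:[0,1]\to\Sigma$. Let $u(\xi,r)=h^\xi(\beta(r))$. We consider two cases.
\begin{enumerate}[(a)]
\item The path $\beta$ is closed, and $u$ is a map of a cylinder $S$.
\item The path $\beta$ runs from $x_-$ to $x_+$, where $x_\pm$ are fixed points of $h_t$ whose orbits under the isotopy are capped by discs. Gluing in the caps extends $u$ to a disc $S$. Let $B_\pm\in\widetilde{SL}(2,\R)$ be the linearized isotopy along the orbit of $x_\pm$, in a frame that extends over the cap.
\end{enumerate}
In both cases, the oriented boundary of $u$ is $h_t\beta-\beta$.

\begin{lemma}\label{lem:path}
In case (a), $\int_\beta\sigma_t=\kappa\int_u\omega_*$. In case (b), if $B_+\ge\id$ and $B_-\le\id$, then $\int_\beta\sigma_t\le\kappa\int_u\omega_*$.
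\end{lemma}

\begin{proof}
Let $\alpha=\tilde\omega_t(\partial_tF,dF\,\cdot\,)$, and define $\alpha'$ from $F'$ in the same way. Differentiating $F=F'\circ h$ and $F'^*\tilde\omega_t=\omega_*$ in time gives
\[
\sigma_t=\alpha-h_t^*\alpha',\qquad d\alpha'=F'^*(\tilde K\tilde\omega_t)-\kappa\omega_*.
\]
Choose oriented orthonormal frames of $u^*T\Sigma$, for the metric $(\psi_t)_*g_t$, and of $(F'\circ u)^*T\tilde\Sigma$. They determine continuous polar angles $\theta(r)$ and $\theta'(r)$ of $dF$ and $dF'$ at $\beta(r)$. The contributions of $\partial_t\psi_t$ and of $\tau$ cancel in $\alpha-\alpha'$. Thus \eqref{eq:angle} and Stokes' theorem give
\[
\int_\beta(\alpha-\alpha')=-\bigl[\theta-\theta'\bigr]_{r=0}^{r=1}+\int_uF'^*(\tilde K\tilde\omega_t).
\]
Adding $\int_\beta(\alpha'-h_t^*\alpha')=-\int_ud\alpha'$, we obtain
\[
\int_\beta\sigma_t=\kappa\int_u\omega_*-\bigl[\theta-\theta'\bigr]_{r=0}^{r=1}.
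\]

Let $Q(\xi,r)\in\widetilde{SL}(2,\R)$ be a continuous lift of the matrix of $dF'$ at $u(\xi,r)$. Let $B(r)$ be the lift of the matrix of $dh_t$ at $\beta(r)$ that is defined by the isotopy. We may take
\[
\theta(r)=\Theta\bigl(Q(1,r)B(r)\bigr),\qquad\theta'(r)=\Theta\bigl(Q(0,r)\bigr).
\]
In case (a), $B(1)=B(0)$, and $Q(\xi,1)$ differs from $Q(\xi,0)$ by a deck transformation independent of $\xi$. So the bracket vanishes.

In case (b), $Q$ is defined on the whole disc $S$, and hence $Q(1,r)=Q(0,r)$ for $r=0,1$. Also $B(1)=B_+$ and $B(0)=B_-$. By \eqref{eq:monotone}, the bracket is non-negative.
\end{proof}

\begin{lemma}\label{lem:flux}
Each $h_t$ is Hamiltonian, and $\sigma_t=h_t^*d\mathsf G_t$ for a smooth family of functions $\mathsf G_t$.
\end{lemma}

\begin{proof}
For small $s$, the map $h_s$ is homotopic to the identity along short geodesics. It is therefore smoothly isotopic to the identity and, by Moser's argument, symplectically isotopic to it. This settles the case of the sphere.

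In positive genus, we may assume that the tracks of this isotopy are homotopic to the short geodesics. This is automatic in genus at least two, and on the torus we compose with a loop of translations. Extend the isotopy to each $h_t$ by following the family $(h_t)$ from $s$ to $t$.

For an embedded loop $\beta$, let $m(t)=\int_u\omega_*$ be the flux through $\beta$. Lemma~\ref{lem:path} gives $m'=\int_\beta\sigma_t=\kappa m$. For small $t$, the number $m(t)$ is the signed area between the embedded loops $\beta$ and $h_t\beta$ in a thin annulus around $\beta$. Thus $m(t)\to0$ as $t\to0$, and so $m\equiv0$. It follows that $\sigma_t$ is exact. Finally, the endpoint of a symplectic isotopy with zero flux is Hamiltonian \cite{Ban78}.
\end{proof}

\subsection{The spectral norm}

We use the convention $\omega_*(X_{\mathsf H},\cdot)=d\mathsf H$, so that the flow turns counterclockwise near a maximum of $\mathsf H$. The action of a $1$-periodic orbit $x(\xi)$ with capping disc $\mathcal D$ is $\mathcal A=\int_0^1\mathsf H(\xi,x(\xi))\,d\xi+\int_{\mathcal D}\omega_*$. The spectral invariants of Schwarz and Oh \cite{Sch00,Oh05} assign a number $\gamma(\mathsf H)\ge0$ to each Hamiltonian on $\Sigma$. It is the sum of the invariants of the unit class for the isotopy and for its inverse; see \cite[Section~1.1]{Sey13} for a summary. We use three facts.
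\begin{enumerate}[(S1)]
\item The number $\gamma(\mathsf H)$ depends only on the homotopy class of the isotopy with fixed endpoints. It is Lipschitz with respect to the norm $\int_0^1\operatorname{osc}\mathsf H\,d\xi$.
\item If the time-one map is non-degenerate, then $\gamma(\mathsf H)=\mathcal A(x_+)-\mathcal A(x_-)$ for two capped orbits. The Conley--Zehnder indices of $x_+$ and $x_-$ are those of a non-degenerate maximum and minimum, respectively, of a $C^2$-small autonomous Hamiltonian.
\item The infimum $\|h\|_\gamma$ of $\gamma(\mathsf H)$ over all $\mathsf H$ generating $h$ vanishes only for $h=\id$. By Seyfaddini's theorem \cite{Sey13}, $\|h\|_\gamma\to0$ when $h\to\id$ uniformly.
\end{enumerate}

The linearized flows at the orbits in (S2) satisfy
\begin{equation}\label{eq:index}
\vartheta<B_+(\vartheta)<\vartheta+2\pi,\qquad\vartheta-2\pi<B_-(\vartheta)<\vartheta.
\end{equation}
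Indeed, the path defining $B_+$ has the index of a short counterclockwise rotation, so it is homotopic to one through non-degenerate paths. Along the homotopy the endpoint has trace less than $2$, and hence no positive eigenvalue. The strict inequalities are therefore preserved. The argument for $B_-$ is the same.

\begin{lemma}\label{lem:gamma}
For $0<s<t\le T$, we have $\|h_t\|_\gamma\le e^{\kappa(t-s)}\|h_s\|_\gamma$.
\end{lemma}

\begin{proof}
Take any Hamiltonian isotopy from $\id$ to $h_s$, and follow it by the family $(h_{t'})_{s\le t'\le t}$. Let $\gamma(t)$ be the value of $\gamma$ on the resulting isotopy. It suffices to show that $\gamma(t)\le e^{\kappa(t-s)}\gamma(s)$.

Choose a finite-dimensional space of functions whose differentials span every cotangent space of $\Sigma$. For $\phi$ in this space, precede the isotopy by the time-one flow of $\phi$. This defines a function $\gamma_\phi(t)$. By (S1), these functions are uniformly Lipschitz and converge uniformly to $\gamma(t)$ as $\phi\to0$. By the theorems of Sard and Fubini, there is a sequence $\phi_j\to0$ for which the perturbed endpoint is non-degenerate for almost every $t$.

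Fix a time $t$ at which all these endpoints are non-degenerate and all $\gamma_{\phi_j}$ are differentiable. For each $j$, there are finitely many capped orbits of the two indices in (S2). They continue smoothly to nearby times, and the action of the orbit through $x$ has derivative $\mathsf G_t(x)$. One pair of branches realizes $\gamma_{\phi_j}$ along a sequence of times tending to $t$. Hence there are capped orbits $x^j_\pm$ satisfying \eqref{eq:index} with
\[
\gamma_{\phi_j}(t)=\mathcal A(x^j_+)-\mathcal A(x^j_-),\qquad\gamma_{\phi_j}'(t)=\mathsf G_t(x_+^j)-\mathsf G_t(x_-^j).
\]

From any subsequence we can extract one along which $x^j_\pm$ converge to capped orbits $x_\pm$ of the unperturbed isotopy. Here the caps cause no difficulty: they are unique up to homotopy in positive genus, and \eqref{eq:index} determines them on the sphere. In the limit, $B_+\ge\id$, $B_-\le\id$, and $\mathcal A(x_+)-\mathcal A(x_-)=\gamma(t)$.

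Join $x_-$ to $x_+$ by a path $\beta$. Since $\omega_*(\partial_\xi u,\partial_ru)=\partial_r(\mathsf H\circ u)$, the disc of case (b) has area $\mathcal A(x_+)-\mathcal A(x_-)$. Lemma~\ref{lem:path} therefore gives
\[
\mathsf G_t(x_+)-\mathsf G_t(x_-)=\int_\beta\sigma_t\le\kappa\gamma(t).
\]
Thus $\limsup_j\gamma_{\phi_j}'(t)\le\kappa\gamma(t)$ for almost every $t$. By Fatou's lemma on each subinterval, $\gamma'\le\kappa\gamma$ almost everywhere.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:unique}}

Let $s\to0$ in Lemma~\ref{lem:gamma}. By (S3), $\|h_t\|_\gamma=0$, so $h_t=\id$ and $f_t=f_t'$. \qed

\section{Continuous dependence up to infinite time}\label{sec:continuity}

To control the limit as $t\to\infty$ uniformly in the data, we need the following stability property.

\begin{proposition}\label{prop:stable}
Let $y_\infty=(g_\infty,\tilde g_\infty,f_\infty)$ be a limit as in Lee's theorem. Given a $C^\infty$ neighborhood of $y_\infty$, every solution that is initially sufficiently $C^\infty$-close to $y_\infty$ stays in that neighborhood for all time.
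\end{proposition}

We use the generalized principle of linearized stability \cite[Theorem~2.1 and Remarks~2.2]{PSZ09}, in the following form. Consider an equation $\dot y+\mathsf A(y)y=\mathsf F(y)$, where $(\mathsf A,\mathsf F)$ is a $C^1$ map from an open subset of the trace space $(X_0,X_1)_{1-1/p,p}$ to $\mathcal L(X_1,X_0)\times X_0$. Let $y_\infty$ be an equilibrium at which $\mathsf A$ has maximal $L^p$ regularity. Suppose that the generator of the linearized flow has compact resolvent and that its nonzero eigenvalues have negative real part. Suppose also that $y_\infty$ lies on a $C^1$ manifold of equilibria whose dimension equals the algebraic multiplicity of $0$. Then $y_\infty$ is stable in the trace space.

\subsection{Proof of Proposition~\ref{prop:stable}}

Write $g=ug_\infty$, $\tilde g=\tilde u\tilde g_\infty$, and $f=\exp_{f_\infty}Y$. We regard \eqref{eq:RF} and the first equation of \eqref{eq:nonparametric} as a system for $(u-1,\tilde u-1,Y)$. The first two components have mean zero, but we do not require $f$ to preserve area. Take $p>4$ and
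\[
X_0=W^{2,p}\times W^{2,p}\times L^p,\qquad X_1=W^{4,p}\times W^{4,p}\times W^{2,p}.
\]
The trace space embeds in $C^{3,\alpha}\times C^{3,\alpha}\times C^{1,\alpha}$. Hence the coefficients, including $\tilde u\circ f$ and $(d\tilde u)\circ f$, are $C^1$ functions of the unknown. The principal part is diagonal and strongly elliptic, so it has maximal regularity.

The linearization is block triangular. Its two metric blocks are $\frac12\Delta+\kappa$, acting on functions of mean zero. Normal projection conjugates the third block to the Jacobi operator of $\Gamma_\infty$. By \cite[Proposition~4.1]{Oh90}, this is $-(dd^*+d^*d)+\kappa$ on $1$-forms on $\Gamma_\infty$. There are three cases.

\emph{Case $\kappa<0$.} All three blocks are negative definite.

\emph{Case $\kappa=0$.} The metric blocks are negative definite. The third is non-positive, with a two-dimensional kernel. The translates of $f_\infty$ form a two-dimensional manifold of equilibria.

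\emph{Case $\kappa>0$.} Each metric block is non-positive with a three-dimensional kernel. The graph is a round sphere of curvature $\kappa/2$, so the third block is non-positive with a six-dimensional kernel. Any two round conformal metrics of area $V$, together with any M\"obius map, form an equilibrium, because a holomorphic graph is minimal. These equilibria form a manifold of dimension $3+3+6$.

In each case, $y_\infty$ is stable in the trace space. Schauder estimates on time intervals of unit length then bound all derivatives uniformly, and interpolation gives stability in $C^\infty$. \qed

\subsection{Proof of Theorem~\ref{thm:main}}

Parts (i) and (ii) are Corollary~\ref{cor:existence} and Proposition~\ref{prop:unique}. For (iii), uniqueness shows that the whole sequence converges in Corollary~\ref{cor:compact}. Continuous dependence for smooth parabolic systems extends the smooth convergence to every interval $[t_0,T]$.

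Now fix a $C^\infty$ neighborhood of $y_\infty$. If $T$ is large, and then $n$ is large, Proposition~\ref{prop:stable} applies at time $T$ both to the $n$th solution and to the limit solution. Both therefore remain in the neighborhood for all $t\ge T$. This gives convergence uniformly on $[t_0,\infty]$. \qed

\subsection{Proof of Corollary~\ref{cor:retraction}}

Given $f\in\mathrm{Homeo}(\Sigma)$, let $\tilde\Sigma$ be $\Sigma$ with the metric $g_*$, oriented so that $f$ preserves orientation. Define $R_t(f)=f_t$ using the datum \eqref{eq:canonical}. This datum has $c=\frac12$ and depends continuously on $f$. Theorem~\ref{thm:main} therefore gives the continuity of $R$, as well as (i). The datum and the equations are natural under isometries and under interchange of the two factors, so (ii) follows from uniqueness.

If $\kappa\le0$, both limit metrics equal $g_*$. Then $f_\infty\in\mathcal M$; for $\kappa=0$ we use that a map with totally geodesic graph is affine. Each $f\in\mathcal M$ gives a stationary solution.

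If $\kappa>0$, then $f_\infty$ is an isometry between two conformal metrics, so again $f_\infty\in\mathcal M$. For $f\in\mathcal M$, the triple $(g_t,f_*g_t,f)$ is a solution, because its graph is totally geodesic at all times. Hence $R_t(f)=f$.

Finally, on the sphere, write $f\in\mathcal M$ in its Cartan decomposition $f=Q\exp Z$, with $Q\in O(3)$ and $Z$ an infinitesimal boost. The homotopy $Q\exp((1-s)Z)$ retracts $\mathcal M$ onto $O(3)$ and has the symmetries in (ii). Concatenating it with $R$ proves the last assertion. \qed

\begin{thebibliography}{JWan24}

\bibitem[Ban78]{Ban78} A.~Banyaga, \emph{Sur la structure du groupe des diff\'eomorphismes qui pr\'eservent une forme symplectique}, Comment. Math. Helv. \textbf{53} (1978).

\bibitem[BM91]{BM91} H.~Brezis and F.~Merle, \emph{Uniform estimates and blow-up behavior for solutions of $-\Delta u=V(x)e^u$ in two dimensions}, Comm. Partial Differential Equations \textbf{16} (1991).

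\bibitem[CCH12]{CCH12} A.~Chau, J.~Chen, and W.~He, \emph{Lagrangian mean curvature flow for entire Lipschitz graphs}, Calc. Var. Partial Differential Equations \textbf{44} (2012).

\bibitem[DL17]{DL17} E.~Di Nezza and C.~H. Lu, \emph{Uniqueness and short time regularity of the weak K\"ahler--Ricci flow}, Adv. Math. \textbf{305} (2017).

\bibitem[Dob21]{Dob21} M.~G. Dobbins, \emph{A strong equivariant deformation retraction from the homeomorphism group of the projective plane to the special orthogonal group}, arXiv:2108.02134.

\bibitem[EH91]{EH91} K.~Ecker and G.~Huisken, \emph{Interior estimates for hypersurfaces moving by mean curvature}, Invent. Math. \textbf{105} (1991).

\bibitem[Fat80]{Fat80} A.~Fathi, \emph{Structure of the group of homeomorphisms preserving a good measure on a compact manifold}, Ann. Sci. \'Ecole Norm. Sup. \textbf{13} (1980).

\bibitem[Gra89]{Gra89} M.~A. Grayson, \emph{Shortening embedded curves}, Ann. of Math. \textbf{129} (1989).

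\bibitem[GZ17]{GZ17} V.~Guedj and A.~Zeriahi, \emph{Regularizing properties of the twisted K\"ahler--Ricci flow}, J. Reine Angew. Math. \textbf{729} (2017).

\bibitem[Ham74]{Ham74} M.-E. Hamstrom, \emph{Homotopy in homeomorphism spaces, TOP and PL}, Bull. Amer. Math. Soc. \textbf{80} (1974).

\bibitem[HLZ18]{HLZ18} X.~Han, J.~Li, and L.~Zhao, \emph{A mean curvature flow along a K\"ahler--Ricci flow}, Internat. J. Math. \textbf{29} (2018).

\bibitem[Hui90]{Hui90} G.~Huisken, \emph{Asymptotic behavior for singularities of the mean curvature flow}, J. Differential Geom. \textbf{31} (1990).

\bibitem[Kne26]{Kne26} H.~Kneser, \emph{Die Deformationss\"atze der einfach zusammenh\"angenden Fl\"achen}, Math. Z. \textbf{25} (1926).

\bibitem[KL12]{KL12} H.~Koch and T.~Lamm, \emph{Geometric flows with rough initial data}, Asian J. Math. \textbf{16} (2012).

\bibitem[Lau13]{Lau13} J.~Lauer, \emph{A new length estimate for curve shortening flow and low regularity initial data}, Geom. Funct. Anal. \textbf{23} (2013).

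\bibitem[Lee26]{Lee26} P.-H. Lee, \emph{Deforming area-preserving maps between surfaces by mean curvature flow coupled with Ricci flow}, arXiv:2609.19724.

\bibitem[LW26]{LW26} T.-K. Lee and M.-T. Wang, \emph{Almost isoclinic Lagrangian mean curvature flow}, arXiv:2611.36660.

\bibitem[Mun60]{Mun60} J.~Munkres, \emph{Obstructions to the smoothing of piecewise-differentiable homeomorphisms}, Ann. of Math. \textbf{72} (1960).

\bibitem[Oh90]{Oh90} Y.-G. Oh, \emph{Second variation and stabilities of minimal Lagrangian submanifolds in K\"ahler manifolds}, Invent. Math. \textbf{101} (1990).

\bibitem[Oh05]{Oh05} Y.-G. Oh, \emph{Spectral invariants, analysis of the Floer moduli space, and geometry of the Hamiltonian diffeomorphism group}, Duke Math. J. \textbf{130} (2005).

\bibitem[OU41]{OU41} J.~C. Oxtoby and S.~M. Ulam, \emph{Measure-preserving homeomorphisms and metrical transitivity}, Ann. of Math. \textbf{42} (1941).

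\bibitem[PW18]{PW18} J.~Palmer and C.~Woodward, \emph{Invariance of immersed Floer cohomology under Maslov flows}, arXiv:1804.06799.

\bibitem[PSZ09]{PSZ09} J.~Pr\"uss, G.~Simonett, and R.~Zacher, \emph{On convergence of solutions to equilibria for quasilinear parabolic problems}, J. Differential Equations \textbf{246} (2009); arXiv:0807.1539.

\bibitem[Sch00]{Sch00} M.~Schwarz, \emph{On the action spectrum for closed symplectically aspherical manifolds}, Pacific J. Math. \textbf{193} (2000).

\bibitem[Sey13]{Sey13} S.~Seyfaddini, \emph{$C^0$-limits of Hamiltonian paths and the Oh--Schwarz spectral invariants}, Int. Math. Res. Not. (2013); arXiv:1109.4123.

\bibitem[Smo02]{Smo02} K.~Smoczyk, \emph{Angle theorems for the Lagrangian mean curvature flow}, Math. Z. \textbf{240} (2002).

\bibitem[Tal65]{Tal65} G.~Talenti, \emph{Sopra una classe di equazioni ellittiche a coefficienti misurabili}, Ann. Mat. Pura Appl. \textbf{69} (1965).

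\bibitem[TY02]{TY02} R.~P. Thomas and S.-T. Yau, \emph{Special Lagrangians, stable bundles and mean curvature flow}, Comm. Anal. Geom. \textbf{10} (2002).

\bibitem[ToY23]{ToY23} P.~M. Topping and H.~Yin, \emph{Uniqueness of Ricci flows from nonatomic Radon measures on Riemann surfaces}, arXiv:2306.08398.

\bibitem[JWan24]{JWan24} J.~Wan, \emph{Sharp interior gradient estimate for area decreasing graphical mean curvature flow in arbitrary codimension}, arXiv:2407.05602.

\bibitem[Wan01a]{Wan01a} M.-T. Wang, \emph{Mean curvature flow of surfaces in Einstein four-manifolds}, J. Differential Geom. \textbf{57} (2001).

\bibitem[Wan01b]{Wan01b} M.-T. Wang, \emph{Deforming area preserving diffeomorphism of surfaces by mean curvature flow}, Math. Res. Lett. \textbf{8} (2001).

\bibitem[Wan04]{Wan04} M.-T. Wang, \emph{The mean curvature flow smoothes Lipschitz submanifolds}, Comm. Anal. Geom. \textbf{12} (2004).

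\bibitem[Wan08]{Wan08} M.-T. Wang, \emph{A convergence result of the Lagrangian mean curvature flow}, Third International Congress of Chinese Mathematicians, AMS/IP Stud. Adv. Math. \textbf{42} (2008).

\end{thebibliography}
\end{document}
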